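\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{claim}[Theorem]{Claim}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\tmix}{T_{\rm mix}}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\sigma}

\begin{document}

\title[Low temperature Potts dynamics]{Polynomial mixing for the low
temperature Potts model with monochromatic boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

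\begin{abstract}
We study the single-site Glauber dynamics of the ferromagnetic Potts model
on $\bbZ^d$, $d\ge2$, with $q\ge3$ colours at low temperature. If the
boundary of a region has a single colour, domains of the other colours are
expected to disappear in a time polynomial in their size. The methods
developed for this problem in the Ising model use attractivity, which the
Potts dynamics lacks. For $\beta\ge\beta_0(d)+2\log q$ we prove that: i) the
relaxation and mixing times in any subset of a cube of side $L$, with
monochromatic boundary conditions, are at most $(e^\beta L)^{C(d)}$; ii) in
the ordered phase on $\bbZ^d$ the time correlations of local functions
decay at least as a stretched exponential. The proof goes through an
auxiliary kinetically constrained dynamics, in which a cluster may change
colour only if its cross sections are of logarithmic size.
\end{abstract}

\maketitle

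\section{Introduction}

In the stochastic Potts model every site of $\bbZ^d$ carries one of $q$
colours. At rate one each site redraws its colour, choosing $c$ with
probability proportional to $e^{\beta n_c}$, where $n_c$ is the number of
its neighbours of colour $c$. The case $q=2$ is the stochastic Ising model.
For $q\ge3$ the process is a standard model of grain growth, in which
domains of several colours form a network of walls and junctions.

For large $\beta$ there are $q$ ordered phases. With free or periodic
boundary conditions the passage from one to another takes a time
exponential in $L^{d-1}$, where $L$ is the side of the system (see
\cite{Thomas} for $q=2$ and \cite{BCT} for large $q$). A monochromatic
boundary should remove this bottleneck. Foreign domains should then shrink
by curvature, in a time of order $L^2$ \cite{Lifshitz,HF}.

Even for $q=2$ a polynomial bound proved hard to obtain. In $d=2$ the mixing
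time was successively bounded by $\exp(L^{1/2+o(1)})$ \cite{M94},
$\exp(L^{\epsilon})$ \cite{MT} and $L^{O(\log L)}$ \cite{LMST}, and recently
by a polynomial, at all subcritical temperatures, by Ganguly and Gheissari
\cite{GG}. For $d\ge3$ see the bound $\exp(L^{d-2+o(1)})$ of
\cite{Sugimine}. The Ising dynamics is attractive, so one can follow just
the two extreme initial conditions and censor updates. For $q\ge3$ these
tools are missing, and the initial condition may be an arbitrary network of
domains. Fast mixing is known at high temperature \cite{YK}, on trees with
monochromatic boundary \cite{MSW,CGG}, and for non-local cluster dynamics in
the plane \cite{Ullrich,BS}. For the single-site dynamics at low temperature
we know of no earlier bound that improves the exponent in the general
estimate $\exp(O(L^{d-1}))$ \cite{SFlour}, even in $d=2$.

In section \ref{sec:results} we state a polynomial bound valid in every
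dimension, with an exponent independent of $q$ and $\beta$, and we deduce
stretched exponential relaxation in the ordered phase.

The strategy comes from the work of Cancrini, Martinelli, Roberto and
Toninelli on kinetically constrained spin models \cite{CMRT}. They introduce
an auxiliary dynamics with large moves, allowed only under a scale dependent
constraint that rarely fails in equilibrium. They prove a Poincar\'e
inequality for it and then break each allowed move into single flips. We
use this idea, though not the bisection with which it is combined there. In
section \ref{sec:aux} the large move is the recolouring of a cluster, and
the constraint asks that the cluster be thin. The constrained dynamics turns
out to be dominated by an attractive process, which coincides with it when
no thick cluster is present. Section \ref{sec:proof} returns to single flips.

The attractive process is controlled in section \ref{sec:helix}. We embed
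the region in a helical graph on which the interface between two phases has
a single step. The step can be translated at polynomial cost by carrying a
small defect along it, much as a vacancy is carried along a path in
\cite[Section 6.2]{CMRT}. Repeated translations sweep the interface across
the region.

Several other ingredients are borrowed. The representation of one colour
against the rest, and its positive correlations, go back to
\cite{ES,CM,Haggstrom}. The exchange of disagreement clusters is from
\cite{vdB,Sheffield}, and the encoding of a path by a complementary
configuration is from \cite{JS}. Our Peierls estimate rests on the
inequality of \cite{RS,AK}. The comparison of an interface with its own
translates is familiar from Aubry--Mather theory and from \cite{Sheffield}.

\section{The models}

\subsection{Setting and notation}
We work on a $2d$-regular graph, which is $\bbZ^d$ until section
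\ref{sec:helix}. We write $\partial W$ for the outer vertex boundary of $W$.
An edge is \emph{broken} in a colouring $\s$ if its endpoints have different
colours. Let
\[
a=e^{-\beta},\qquad p=1-a .
\]
Given a finite set $W$ and fixed colours outside $W$, the Potts measure
gives $\s$ a weight $a^{H(\s)}$, where $H$ counts the broken edges. Sites
outside $W$ are called \emph{pinned}. If they all have colour $1$ the measure
is denoted by $\mu_W$. We call colour $1$ \emph{red} and the colours
$2,\dots,q$ \emph{blue}. The colouring obtained from $\s$ by giving $x$ the
colour $c$ is $\s^{x,c}$.

\subsection{The Markov process}
The Glauber dynamics in $\La$ is the reversible chain with Dirichlet form
\[
\cD_\La(h)=\sum_{x\in\La}\mu_\La(\Var_x h),
\]
where $\Var_x$ is the variance given all colours except $\s_x$. Its spectral
gap is $\gap(\La)=\inf_h\cD_\La(h)/\Var(h)$. Its mixing time $\tmix(\La)$ is
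the first time at which the total variation distance from $\mu_\La$ is at
most $1/4$ for every initial condition. For any reversible chain with
stationary law $\nu$ one has \cite{LP}
\begin{equation}\label{eq:gapmix}
\log 2\le \gap\cdot\,\tmix\le \log(4/\min\nu).
\end{equation}

\subsection{A partial cluster representation}
Suppose that all pinned sites have colour $1$ or $2$. Given $\s$, open
independently with probability $p$ each edge whose endpoints have the same
blue colour, and let $\omega$ be the set of open edges. The weight of
$(\s,\omega)$ is a product over edges. An open edge contributes $p$, an edge
with two red endpoints contributes $1$, and any other edge contributes $a$.
A \emph{cluster} is a component of the blue sites under $\omega$. All pinned
blue sites count as belonging to one cluster.

Let $s$ be the indicator of the blue sites. We call $\xi=(s,\omega)$ the
\emph{shadow} of $(\s,\omega)$. It is a $0$--$1$ vector indexed by sites and
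edges, in which open edges have blue endpoints. Under the coordinatewise
order, shadows form a distributive lattice. Given $\xi$, the $k(\xi)$
clusters without pinned sites have independent uniform blue colours. Hence
$\xi$ has weight
\begin{equation}\label{eq:weight}
w(\xi)=a^{\#\{\text{edges with a blue endpoint}\}}\,(p/a)^{|\omega|}\,(q-1)^{k(\xi)} .
\end{equation}
The conditional probability $p_u(\xi)$ that $\xi_u=1$, given the other
coordinates, is as follows. For an unpinned site $x$ with $j$ red neighbours,
\begin{equation}\label{eq:site}
p_x=\begin{cases}1&\text{if some edge at $x$ is open,}\\
\dfrac{(q-1)a^j}{1+(q-1)a^j}&\text{otherwise.}\end{cases}
\end{equation}
For an edge $e$, with $p'=p/(p+(q-1)a)<p$,
\begin{equation}\label{eq:edge}
p_e=\begin{cases}0&\text{if an endpoint is red,}\\
p&\text{if the endpoints lie in one cluster of $\omega\setminus e$,}\\
p'&\text{otherwise.}\end{cases}
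\end{equation}
These functions are increasing in $\xi$. Broken edges are closed and
$1-p'\le qa$, so
\begin{equation}\label{eq:broken}
\bbP(k\text{ given edges are broken and have blue endpoints})\le(qa)^k .
\end{equation}
Under $\mu_W$ the same bound holds with no condition on the endpoints, by
the same argument in the usual Edwards--Sokal coupling \cite{ES}.

\subsection{Exchanging two configurations}
Let $D=\{x:\s_x\ne\s'_x\}$, and let $\eta,\eta'$ be obtained by exchanging
$\s$ and $\s'$ on a set $S$. Inspection of each edge gives
\begin{equation}\label{eq:swap}
H(\eta)+H(\eta')\le H(\s)+H(\s')+2\,\#\{\text{edges from }D\cap S\text{ to }D\setminus S\}.
\end{equation}
Now let $\s,\s'$ be independent samples of one Potts measure $\nu$, and let
$S$ be the component of a site $y$ in $D$ (empty if $y\notin D$). The
exchange is then an involution that preserves $\nu\otimes\nu$ and
interchanges the two colours at $y$. Therefore, with
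$\psi(c)=\nu(h\mid\s_y=c)$,
\begin{equation}\label{eq:psi}
\bbE\bigl[h(\s)-h(\eta)\mid\s_y,\s'_y\bigr]=\psi(\s_y)-\psi(\s'_y).
\end{equation}

\section{Main results}\label{sec:results}

\begin{Theorem}\label{th:main}
For every $d\ge2$ there are constants $\beta_0$ and $C$, depending only on
$d$, with the following property. If $q\ge3$,
$\beta\ge\beta_0+2\log q$, $L\ge1$ and $\La\subset\{1,\dots,L\}^d$, then
\[
\gap(\La)^{-1}\le(e^\beta L)^C\qquad\text{and}\qquad\tmix(\La)\le(e^\beta L)^C .
\]
\end{Theorem}

The proof occupies sections \ref{sec:aux}--\ref{sec:helix}. Throughout, $C$
denotes a constant depending only on $d$, whose value may change, and
$\beta_0$ is chosen last. We set
\[
n=\lceil e^\beta L\rceil,\qquad \varepsilon(t)=n^{2d+4}e^{-\beta t/400}.
\]
Thus $n$ is as large as we wish, $q\le a^{-1}\le n$, and $qa\le e^{-\beta/2}$.

Our second result concerns the dynamics on $\bbZ^d$, with semigroup $P_t$,
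in the ordered phase $\mu^1=\lim_{\La\uparrow\bbZ^d}\mu_\La$.

\begin{Theorem}\label{th:decay}
There is $\alpha=\alpha(d)>0$ such that, for $q$ and $\beta$ as in Theorem
\ref{th:main} and every local function $g$, there is $A<\infty$ with
\[
\Var_{\mu^1}(P_tg)\le A\exp(-t^\alpha)\qquad\text{for all }t\ge0 .
\]
\end{Theorem}

\begin{proof}
It suffices to prove the bound for $\mu=\mu_\La$ and the dynamics in $\La$,
uniformly over cubes $\La$ that are large compared with $t$. Below, $A$ may
depend on $d,q,\beta,g$. We first show that if $|h|\le1$, $\ell\ge2$, and
$\Delta\subset\La$ is at distance more than $\ell$ from $\partial\La$, then
\begin{equation}\label{eq:weakP}
\Var\bigl(\mu(h\mid\s_\Delta)\bigr)\le A\ell^C\cD_\La(h)+A|\Delta|e^{-\ell}.
\end{equation}

Reveal the sites of $\Delta$ one at a time. Let $\s,\s'$ be conditionally
independent given the sites revealed before $y$, and let $\eta$ be as in
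\eqref{eq:psi}. Each of $\s,\s',\eta$ has law $\mu$. By \eqref{eq:psi} and
Jensen's inequality, the martingale increment at $y$ contributes at most
$\frac12\bbE(h(\s)-h(\eta))^2$ to the variance.

Let $B=y+[-\ell,\ell]^d$. Let $Z(\s)$ be the union of $B^c$ and the blue
components of $\s|_B$ adjacent to $B^c$, and put
$W=B\setminus(Z\cup\partial Z)$. Given $W$ and the colours outside it, the
law inside is $\mu_W$. Call $\bar h$ the corresponding conditional
expectation of $h$.

Consider the components of the set of sites that are blue in $\s$ or in
$\s'$. Every boundary edge of such a component is broken in $\s$ or in
$\s'$. This has probability at most $2^k(qa)^{k/2}$ for $k$ given edges, and
there are at most $C^k$ outer edge boundaries of size $k$ around a given
site \cite{Timar}. So, outside an event of probability $Ae^{-\ell}$, all
these components that meet $B$ have diameter less than $\ell/4$. In that
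case $W(\eta)=W(\s)$ and $\eta=\s$ outside $W$, whence
$\bar h(\eta)=\bar h(\s)$. It follows that
\[
\bbE(h(\s)-h(\eta))^2\le4\mu(\Var_{\mu_W}h)+Ae^{-\ell}
\le A\ell^C\sum_{x\in B}\mu(\Var_xh)+Ae^{-\ell},
\]
where we applied Theorem \ref{th:main} to $W$. Summing over $y$ gives
\eqref{eq:weakP}.

Assume $|g|\le1$ and $t$ large. By finite speed of propagation
\cite{SFlour}, for $u\le t$ the function $P_ug$ is within $e^{-t}$ of a
function of the colours in $\Delta=[-At,At]^d$. Let $v(u)=\Var(P_ug)$, so
that $v'=-2\cD_\La(P_ug)$. For $\ell\le t$, \eqref{eq:weakP} gives
$v\le-A\ell^Cv'+At^de^{-\ell}$ on $[0,t]$. Hence
$v(t)\le\exp(-t/(A\ell^C))+At^de^{-\ell}$. Take
$\ell=\lceil t^{1/(C+1)}\rceil$.
\end{proof}

\section{Analysis of an auxiliary constrained model}\label{sec:aux}

Fix an integer $1\le R\le n$. A subset of $\La$ is \emph{thin} if it has at
most $6R$ sites on each hyperplane $\{x_2-x_1=\text{const}\}$, and
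\emph{thick} otherwise. Let $U$ consist of the sites of $\La$ and the edges
with both endpoints in $\La$. Note that $|U|\le n^d$.

The \emph{constrained chain} acts on pairs $(\s,\omega)$ in $\La$, with red
boundary. Each $u\in U$ rings at rate one, and the following variables are
then resampled from their conditional law.
\begin{enumerate}[(a)]
\item If $u$ is a site with no open edge, we resample $\s_u$.
\item If $u$ is a site with an open edge, we resample the colour of its
cluster, provided the cluster is thin.
\item If $u$ is an edge, we look at the clusters of $\omega\setminus u$ that
contain its endpoints. Keeping $s$ fixed, we resample jointly $\omega_u$ and
the colours of those among them that are thin.
\end{enumerate}
Each update is a conditional expectation, so the chain is reversible for the
joint law of $(\s,\omega)$.

\begin{Theorem}\label{th:aux}
There is $\kappa=\kappa(d)$ such that, for
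$R=\lceil\kappa\beta^{-1}\log n\rceil$, the constrained chain has spectral
gap at least $n^{-C}$.
\end{Theorem}

We begin with the effect of an update on the shadow. The coordinate $\xi_u$
becomes $1$ with the probability $p_u(\xi)$ of
\eqref{eq:site}--\eqref{eq:edge}, with one exception. If $u$ is an edge
joining two distinct thick clusters of $\omega\setminus u$, the probability
is $p$ or $0$, according to whether their colours agree or not. Define
\[
\bar p_u(\xi)=\begin{cases}p&\text{in this exceptional case,}\\
p_u(\xi)&\text{otherwise.}\end{cases}
\]
The \emph{majorant chain} is the process on the set $\cX$ of shadows in
$\La$ which, at rate one, sets $\xi_u=1$ with probability $\bar p_u(\xi)$ and
$\xi_u=0$ otherwise. It need not be reversible. It is attractive, because
the event that the endpoints of an edge are either connected or both in
thick clusters is increasing. Its generator is
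\[
\cM f=\sum_{u\in U}(\bar p_u-\xi_u)\nabla_uf .
\]
Here $\nabla_uf$ is the value of $f$ with $\xi_u=1$ minus its value with
$\xi_u=0$, and is zero if one of these two vectors is not a shadow. Let
$\top$ and $\bot$ be the largest and smallest elements of $\cX$. The proof
of the next result is deferred to section \ref{sec:helix}.

\begin{Proposition}\label{prop:flat}
There is $C_1=C_1(d)$ such that the following hold for all $1\le R\le n$.
\begin{enumerate}[(i)]
\item In equilibrium a thick cluster exists with probability at most
$\varepsilon(R)$.
\item If $f:\cX\to[0,1]$ is increasing and $|\cM f|\le\lambda\le1$, then
\[
f(\top)-f(\bot)\le n^{C_1}\bigl(\lambda+\varepsilon(R)\bigr)^{1/2}+n^{-2d}.
\]
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{th:aux}]
Let $\lambda=n^{-2C_1-4d}$ and $t_*=1/\lambda$. Choose $\kappa$ so that
$\varepsilon(R)\le\lambda n^{-d-1}$. We drive all chains by the same clocks,
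and we use one uniform mark per ring to decide the new value of $\xi_u$.
Colours are drawn afterwards, identically in two copies whenever their
conditional laws agree. Let $Z^\top,Z^\bot$ be the majorant chains started
from $\top,\bot$. Every majorant chain lies between them, and the shadow of
every constrained chain lies below $Z^\top$.

For $u\in U$ let $f_u(\xi)$ be the probability that the majorant chain
started from $\xi$ has coordinate $u$ equal to $1$ at an independent
exponential time of rate $\lambda$. Then $f_u$ is increasing and
$\cM f_u=\lambda(f_u-\xi_u)$. Proposition \ref{prop:flat} gives
$f_u(\top)-f_u(\bot)\le3n^{-2d}$. Coalescence is permanent, and the
exponential time is less than $t_*$ with probability more than $1/2$. Hence
\[
\bbP(Z^\top_{t_*}\ne Z^\bot_{t_*})\le6n^{-d}.
\]

Run two copies of the constrained chain, one stationary and one from an
arbitrary state. With probability at least $3/4$, all the following occur:
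\begin{enumerate}[(1)]
\item $Z^\top$ and $Z^\bot$ coalesce by time $t_*$;
\item the majorant chains restarted from $\top$ and $\bot$ at time $t_*$
coalesce by time $2t_*$;
\item the stationary copy has no thick cluster during $[0,3t_*]$;
\item every site rings during $[2t_*,3t_*]$.
\end{enumerate}
For (3) we used that the failure probability is at most
$(1+3t_*|U|)\varepsilon(R)\le4/n$.

By (3), the stationary shadow follows the majorant rule. By (1), it equals
$Z^\top$ during $[t_*,3t_*]$. The other shadow lies below $Z^\top$, so it too
has no thick cluster in that interval and follows the majorant rule. By (2),
the two shadows agree during $[2t_*,3t_*]$. In this last interval every
update recolours the same set in the same way in both copies, so by (4) the
copies agree at time $3t_*$. The mixing time is thus at most $3t_*$, and
\eqref{eq:gapmix} bounds the gap.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

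Take $R$ as in Theorem \ref{th:aux}, so that $e^{\beta R}\le n^C$. Let $h$ be
a function of $\s$ alone. Then
\begin{equation}\label{eq:renorm}
\Var_{\mu_\La}(h)\le n^C\sum_{u\in U}\bbE\bigl(h(\s')-h(\s)\bigr)^2,
\end{equation}
where $(\s,\omega)$ is in equilibrium and $\s'$ is the colouring after an
update at $u$. We bound the term of a given $u$.

Let $\omega^\circ=\omega\setminus u$. The update recolours a set $K$ which is
a single site or a union of at most two thin clusters of $\omega^\circ$.
Order $\La$ by the value of $x_2-x_1$, breaking ties in a fixed way. For
$y\in\La$ let $\s^y$ agree with $\s'$ on the sites $\le y$ and with $\s$ on
the others. These colourings lead from $\s$ to $\s'$ one site at a time.
Obtain $\omega^y$ from $\omega^\circ$ by closing the edges of $K$ that join a
site $\le y$ to a site $>y$.

The endpoints of these edges lie on the hyperplane of $y$ or on one of the
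two adjacent ones, and $K$ has at most $36R$ sites there. So
$(\s^y,\omega^y)$ is an allowed pair, with weight at least $a^{CR}$ times
that of $(\s,\omega)$.

Given $u$, $y$ and $(\s^y,\omega^y)$, there are at most $8q^42^{72dR}$
possibilities for $(\s,\omega,\s')$. Indeed, specify which endpoints of $u$
are recoloured, and explore their clusters in $\omega^\circ$. The edges can
be read from $\omega^y$, except at sites on the three hyperplanes, each of
which requires $2d$ further bits. It then remains to specify $\omega_u$ and
the old and new colours.

Consequently $\bbP(\s^y=\tau)\le n^C\mu_\La(\tau)$ for every $\tau$. By the
Cauchy--Schwarz inequality,
\[
\bbE\bigl(h(\s')-h(\s)\bigr)^2\le n^C\sum_{y\in\La}\sum_c
\mu_\La\Bigl(\bigl(h(\s^{y,c})-h(\s)\bigr)^2\Bigr)\le n^C\cD_\La(h).
\]
The last step uses that every colour has conditional probability at least
$a^{2d}/q$ at every site. With \eqref{eq:renorm} this gives
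$\gap(\La)\ge n^{-C}$. Since $\log(1/\min\mu_\La)\le n^C$, the bound on the
mixing time follows from \eqref{eq:gapmix}.\qed

\section{The helical model}\label{sec:helix}

In this section we prove Proposition \ref{prop:flat}.

\subsection{Geometry}
Let $m=2n+1$ and
\[
v_1=n,\qquad v_2=n+1,\qquad v_i=mn^{i-2}\quad(3\le i\le d).
\]
The \emph{helical graph} has vertex set $\bbZ$ and edges $\{x,x+v_i\}$. The
map $\iota(z)=\sum_iz_iv_i$ does not vanish at any $z\in\bbZ^d$ with
$0<\|z\|_\infty<n$. Hence, for every $k\in\bbZ$, the map $\iota+k$ embeds
$\La\cup\partial\La$ as an induced subgraph contained in $[k,k+3n^d]$. We
call $\La_k$ the image of $\La$.

The edges of types $v_1$ and $v_2$ are called \emph{planar}. They form the
square lattice on the cylinder $\mathbb R^2/\bbZ(n+1,-n)$, with $v_1$
pointing east and $v_2$ north. Let $B(x,\ell)$ be the ball of radius $\ell$
for planar edges. Words such as connected and component refer to all edges.

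Let $\theta(x)=2x\bmod m\in\{0,\dots,m-1\}$. Its level sets are the
\emph{fibres}, and distances between fibres are measured modulo $m$. We have
$\theta(\iota(z))\equiv z_2-z_1$, so the hyperplanes of section
\ref{sec:aux} are mapped into fibres. Along any edge $\theta$ changes by at
most one. A ball $B(x,\ell)$ has at most $2\ell+1$ sites in each fibre,
since it lies within $(n+1)\ell$ of $x$ in $\bbZ$.

Put $N=n^{d+1}$. For an interval $I\subset[-N-1,N]$, let $\pi_I$ be the Potts
measure on $I$ with colour $2$ pinned to its left and colour $1$ to its
right. The measures $\pi_I$, and the measures $\mu_W$ with
$W\subset[-N,N]$, are called \emph{admissible}. Under these measures all
broken edges lie in $[-2N,2N]$.

Fix a colour $c$. Consider the oriented dual edges of the cylinder that have
colour $c$ on their right and another colour on their left. Join them into
closed paths, turning right when there is a choice. These paths are the
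\emph{contours} of colour $c$. The successor of an edge depends only on the
four sites around its endpoint. After rounding corners, the contours of one
colour are disjoint simple curves. Each is either contractible or
\emph{winding}, that is, it goes once around the cylinder. Consecutive
winding contours of one colour have opposite orientations.

\subsection{A Peierls estimate}
For a finite set $\cS$ of oriented dual edges let
\[
b(\cS)=\min(\#\text{north},\#\text{south})+\min(\#\text{east},\#\text{west}).
\]
A union of contractible contours has $b(\cS)=|\cS|/2$. So does a union of two
winding contours of opposite orientations.

\begin{Lemma}\label{lem:peierls}
Under an admissible measure, the probability that all edges of $\cS$ belong
to red contours is at most $2^{|\cS|}e^{-\beta b(\cS)/8}$. The same holds
for blue contours.
\end{Lemma}

We use the following theorem of Rinott and Saks \cite{RS} and of Aharoni and
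Keich \cite{AK}. For $0$--$1$ vectors $\xi^1,\dots,\xi^J$, let
$\xi^{(1)}\le\dots\le\xi^{(J)}$ be obtained by sorting each coordinate. If
nonnegative functions on a finite sublattice of $\{0,1\}^E$ satisfy
$\prod_jf_j(\xi^j)\le\prod_jg_j(\xi^{(j)})$ for all $\xi^1,\dots,\xi^J$, then
$\prod_j\sum_\xi f_j(\xi)\le\prod_j\sum_\xi g_j(\xi)$.

\begin{proof}[Proof of Lemma \ref{lem:peierls}]
Write $b=b(\cS)$. Either event requires at least $|\cS|/2\ge b$ given edges
to be broken, so for $\mu_W$ the lemma follows from the remark after
\eqref{eq:broken}. Consider $\pi_I$, with $I=[i_0,i_1]$. Let $A$ be the event
that all edges of $\cS$ belong to red contours. We show that
\begin{equation}\label{eq:red}
\pi_I(A)\le a^b .
\end{equation}

Declare all edges between pinned blue sites open, which does not affect the
law of $s$. For $1\le j\le J$ let $\cY_j$ be the set of shadows for the
interval $I+j$, and let $A_j\subset\cY_j$ be the translate of $A$. All these
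sets lie in the finite lattice of shadows that are blue and open on
$(-\infty,i_0)$ and red on $(i_1+J,\infty)$. On this lattice define $w$ by
\eqref{eq:weight}, ignoring edges inside $(-\infty,i_0)$ and letting $k$
count the finite clusters. Then $w(A_j)/w(\cY_j)=\pi_I(A)$. The $\cY_j$ are
order intervals whose endpoints increase with $j$. So if $\xi^j\in\cY_j$ for
all $j$, then $\xi^{(j)}\in\cY_j$ for all $j$.

We examine the effect of sorting on $\prod_jw(\xi^j)$. The total number of
open edges is unchanged. Up to a constant, $k$ is the number of blue sites
minus the graphic rank of $\omega$, so it is supermodular. Sorting is a
composition of operations
$(\xi,\xi')\mapsto(\xi\wedge\xi',\xi\vee\xi')$, and therefore
$\sum_jk(\xi^j)$ does not decrease. Finally, for an edge $e=(x,x+v_i)$, let
$U_e$ and $D_e$ count the $j$ for which its endpoints are (blue, red) and
(red, blue) respectively. Sorting lowers by $\min(U_e,D_e)$ the number of $j$
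for which $e$ has a blue endpoint. Thus
\[
\prod_jw(\xi^j)\le a^{\sum_e\min(U_e,D_e)}\prod_jw(\xi^{(j)}).
\]

Suppose that $\xi^j\in A_j$ for all $j$. Let $x\in[J_0,J-J_0]$, where $J_0$
is large but independent of $J$. Each north or south edge of $\cS$ is
translated onto the dual of $e=(x,x+v_1)$ by exactly one $j$. Hence
$U_e\ge\#\text{north}$ and $D_e\ge\#\text{south}$. The same applies to
$(x,x+v_2)$ with west and east. So the exponent above is at least
$b(J-2J_0)$. The theorem, with $f_j=w1_{A_j}$ and
$g_j=a^{b(J-2J_0)/J}w1_{\cY_j}$, gives $\pi_I(A)^J\le a^{b(J-2J_0)}$. Letting
$J\to\infty$ proves \eqref{eq:red}.

For blue contours, sum over the set $\cS'\subset\cS$ of edges with a red site
on their left. If $|\cS\setminus\cS'|\ge b/2$, then at least $b/4$ given
edges are broken with blue endpoints, and we apply \eqref{eq:broken}.
Otherwise $b(\cS')\ge b/2$, and we apply \eqref{eq:red} to $\cS'$ with its
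orientation reversed.
\end{proof}

\subsection{Typical configurations}
To a contractible contour of length $\ell$ we associate the \emph{blob}
$(x,\ell)$, where $x\in[-2N,2N]$ is the smallest site it surrounds. We
identify the blob with the ball $B(x,\ell)$, which contains every site
surrounded by the contour. For two colourings $\s,\s'$ let $X$ be the union
of the blobs of all their contractible contours.

Suppose that no colour has two winding contours in $\s$. The indicator of a
colour changes exactly across the contours of that colour. Under $\mu_W$,
this forces $\s=1$ outside $X$. Under $\pi_I$ there is exactly one red
winding contour $\gamma$, and
\begin{equation}\label{eq:offX}
\text{outside $X$, $\s=1$ on the side of $\gamma$ containing $+\infty$, and
$\s=2$ on the other.}
\end{equation}
The net displacement of $\gamma$ is $n$ steps north and $n+1$ steps west.
North and west steps increase $\theta$ by one. South and east steps, which
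we call \emph{backward}, decrease it by one.

We say that $\gamma$ is \emph{$t$-regular} if it has at most $2m$ edges and
any $t$ consecutive edges include at most $t/4$ backward ones. Then $\theta$
advances by at least $j/2-3t/2$ in any $j$ steps. Hence, for any fibre $\Phi$
and any $z\ge0$,
\begin{equation}\label{eq:arc}
\text{$\gamma$ is within $\theta$-distance $z$ of $\Phi$ only along one arc
of at most $4z+3t$ edges.}
\end{equation}

\begin{Lemma}\label{lem:typical}
Let $(\s,\s')$ be any coupling of two admissible measures and let
$1\le t\le n$ be an integer. With probability at least $1-\varepsilon(t)$:
\begin{enumerate}[(i)]
\item no colour has two winding contours, in $\s$ or in $\s'$;
\item if $\s$ has law $\pi_I$, its red winding contour is $t$-regular;
\item for all $z\in[-2N,2N]$ and $\rho\in\{1,40t\}$, the component of $z$ in
$B(z,\rho)\cup X$ has at most $2\rho+1+3t$ sites in each fibre and lies
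within $\theta$-distance $\rho+3t$ of $z$.
\end{enumerate}
\end{Lemma}

In particular, components of $X$ then have at most $6t$ sites in each fibre.
Taking $t=R$ and the measure $\mu_{\La_0}$ proves Proposition
\ref{prop:flat}(i).

\begin{proof}
An arc of $\ell$ edges can be chosen in at most $20N3^\ell$ ways. If (i)
fails, there are two winding contours of one colour with opposite
orientations and total length $\ell\ge2m$. By Lemma \ref{lem:peierls}, this
has probability at most
\[
4\sum_{\ell\ge2m}(20N)^2\,\ell\,6^\ell e^{-\beta\ell/16}\le\varepsilon(t)/4 .
\]

If $\gamma$ has $\ell>2m$ edges, then $b(\gamma)=(\ell-m)/2\ge\ell/4$. A
similar sum bounds the probability by $\varepsilon(t)/4$. Suppose instead
that $\ell\le2m$ and that some arc of $t$ edges has more than $t/4$ backward
steps. Then more than $t/8$ of them have the same direction. The contour has
at least $n$ steps in the opposite direction, so by averaging some arc of
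$t$ edges has at least $tn/(2m)\ge t/5$ such steps. The union of the two arcs
has $b\ge t/8$. The probability is at most
$(20N)^236^te^{-\beta t/64}\le\varepsilon(t)/4$.

We turn to (iii). Fix distinct blobs with total radius $\ell$. A blob
$(x,\ell_i)$ can come from at most $2\cdot3^{\ell_i}$ paths. Each contour is
red or blue and belongs to $\s$ or $\s'$. One of these four classes has total
length at least $\ell/4$, and so has $b\ge\ell/8$. By Lemma
\ref{lem:peierls},
\begin{equation}\label{eq:blobs}
\bbP(\text{all the given blobs are present})\le(48e^{-\beta/64})^\ell
\le\delta^{2\ell},\qquad\delta=e^{-\beta/200}.
\end{equation}

Fix $z$, $\rho$ and a fibre $\Phi$. Two balls \emph{touch} if they intersect
or are joined by an edge. Consider finite trees rooted at $B(z,\rho)$ whose
other vertices are distinct blobs, in which each child touches its parent
and each leaf meets $\Phi$. If (iii) fails at $\Phi$, then such a tree is
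present and its blobs have total radius at least $t$. Indeed, a blob of
radius $\ell$ covers at most $3\ell$ sites of $\Phi$ and extends a chain by
at most $3\ell$ fibres. By \eqref{eq:blobs}, the probability is at most
$\delta^t$ times the total weight of all trees, where a blob of radius
$\ell$ has weight $\delta^\ell$.

Let $\Delta(x)$ be the $\theta$-distance from $x$ to $\Phi$. Let
$G_j(x,\ell)$ be the total weight, root included, of the trees of depth at
most $j$ rooted at the blob $(x,\ell)$. We claim that
\begin{equation}\label{eq:tree}
G_j(x,\ell)\le\delta^{\ell/2}e^{-\Delta(x)} .
\end{equation}
This holds for $j=0$, since a blob meeting $\Phi$ has $\Delta(x)\le\ell$.
Assume it for $j$. If $(x',\ell')$ touches $(x,\ell)$, then $x'$ lies in one
of the $2d+1$ balls $B(x+v,\ell+\ell')$ with $v\in\{0,\pm v_i\}$. Summing
fibre by fibre, the sum $S$ of $G_j$ over the blobs touching $(x,\ell)$
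satisfies
\[
S\le C\sum_{\ell'\ge1}\delta^{\ell'/2}(\ell+\ell')\,
e^{-(\Delta(x)-\ell-\ell'-1)_+}\le\ell\,e^{-(\Delta(x)-\ell)_+}.
\]
Therefore
\[
G_{j+1}(x,\ell)\le\delta^\ell\bigl(e^S-1+1_{\{\Delta(x)\le\ell\}}\bigr)
\le\delta^\ell(\ell e^\ell+1)e^{\ell-\Delta(x)},
\]
which proves \eqref{eq:tree}. The same bound on $S$ shows that the trees
rooted at $B(z,\rho)$ have total weight at most $e^\rho$. Hence (iii) fails
with probability at most $2(4N+1)m\,e^{40t}\delta^t\le\varepsilon(t)/4$.
\end{proof}

\subsection{Moving the interface}
We now fix a second scale, which does not depend on $R$:
\[
r=\lceil400(6d+8)\beta^{-1}\log n\rceil .
\]
Then $\varepsilon(r)\le n^{-4d-4}$, $e^{\beta r}\le n^C$ and $r^2\le n$. Let
$\pi=\pi_{[-N,N]}$, $\hat\pi=\pi_{[-N-1,N]}$ and $(T\s)_x=\s_{x+1}$. For a
Potts measure $\nu$ put
\[
\|\nabla F\|_\nu=\sum_{x\text{ unpinned}}\ \sum_c\ \nu\bigl(|F(\s^{x,c})-F(\s)|\bigr).
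\]

\begin{Lemma}\label{lem:translate}
If $0\le F\le1$, then
$|\pi(F\circ T)-\pi(F)|\le n^C\|\nabla F\|_{\hat\pi}+n^{-4d-3}$.
\end{Lemma}

\begin{proof}
Let $\Gamma(\s)$ be the red winding contour of $\s$ if it is unique and
$r$-regular, and a cemetery value otherwise. Take $\s,\tilde\s$ with law
$\pi$, conditionally independent given a common value of $\Gamma$, and put
$\s'=T\tilde\s$. Both $\s$ and $\s'$ lie in the support of $\hat\pi$. We
work on the event of Lemma \ref{lem:typical} for $(\s,\s')$, with $t=r$. Let
$\gamma=\Gamma(\s)$, and let $\gamma'$ be its translate by $-1$, which is the
red winding contour of $\s'$.

\smallskip\noindent\emph{The path.}
Let $Y$ be the set of sites within planar distance $3$ of an endpoint of an
edge crossed by $\gamma$. Since $1=v_2-v_1$, the set $Y$ contains the four
sites around each vertex of $\gamma$ and of $\gamma'$, and all sites lying
between the two curves. By \eqref{eq:offX}, the disagreement set $D$ is
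contained in $Y\cup X$. Let $K_0$ be the component of $Y\cup D$ containing
$Y$, and let $K_1,K_2,\dots$ be the others, ordered by their smallest sites.

Each $K_i$ has at most $84r$ sites in any fibre $\Phi$. For $i\ge1$ this is
clear, because $K_i\subset X$. A site of $K_0\cap\Phi$ lies in $Y$ or is
joined through $X$ to some $y\in Y$. By Lemma \ref{lem:typical}(iii) with
$\rho=1$, such a $y$ is within $\theta$-distance $3r+1$ of $\Phi$. By
\eqref{eq:arc}, all sites of $Y$ this close to $\Phi$ lie in one ball of
radius $40r$. Now apply (iii) with $\rho=40r$.

List the sites of $K_0$, then those of $K_1$, and so on. Within a component,
list them by increasing $\theta$ and then in the order of $\bbZ$. Let
$\eta_j,\eta'_j$ be obtained by exchanging $\s$ and $\s'$ on the first $j$
sites. Then $(\eta_j)$ leads from $\s$ to $\s'$ in at most $5N$ steps. An
edge of $Y\cup D$ that joins an exchanged site to an unexchanged one lies in
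the current component. It meets the current fibre, the previous one, or the
fibre $0$. So \eqref{eq:swap} gives
\begin{equation}\label{eq:cost}
\pi(\s)\pi(\tilde\s)\le n^C\hat\pi(\eta_j)\hat\pi(\eta'_j).
\end{equation}
Here we used that $H(\tilde\s)=H(\s')$, and that the partition functions of
$\pi$ and $\hat\pi$ differ by a factor at most $qa^{-2d}$. The list depends
only on $\gamma$ and $D=\{\eta_j\ne\eta'_j\}$. Therefore
$(\gamma,j,\eta_j,\eta'_j)$ determines $(\s,\s')$.

\smallskip\noindent\emph{Recovering $\gamma$.}
Say that a colouring \emph{follows} a curve at one of its passages through a
vertex if the incoming edge belongs to a red contour and the outgoing edge
is its successor. For $0\le i\le m$ let $\cA(\gamma,i)$ be the set of
colourings that follow $\gamma'$ wherever the four surrounding sites have
$\theta<i$, and follow $\gamma$ wherever they have $\theta>i$. Define
$\cA'(\gamma,i)$ by interchanging $\gamma$ and $\gamma'$. For every $j$ there
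is an $i$ such that $\eta_j\in\cA(\gamma,i)$ and
$\eta'_j\in\cA'(\gamma,i)$: take the current fibre, or $i=m$ once $K_0$ is
finished.

Given $i$, a colouring belongs to $\cA(\gamma,i)$ for at most
\[
M=80N(2m)^43^{40r}\le n^C
\]
regular curves $\gamma$, and likewise for $\cA'$. Indeed, by \eqref{eq:arc},
two arcs of at most $20r$ edges cover the part of $\gamma$ within
$\theta$-distance $4$ of the fibres $0$ and $i$. At most two arcs remain,
and the colouring follows each of them or its translate. Each remaining arc
is thus determined by its first edge, its length and one bit. To specify
$\gamma$ it suffices to give a starting edge, four lengths, two bits and the
steps of the short arcs.

\smallskip\noindent\emph{The congestion.}
Let $Q=n^{4d+6}M$. Call a regular $\gamma$ \emph{tame} if
$\hat\pi(\cA'(\gamma,i))\le Q\,\pi(\Gamma=\gamma)$ for all $i$. Then
\[
\pi(\Gamma\text{ is regular and not tame})\le\frac1Q\sum_i\sum_\gamma
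\hat\pi(\cA'(\gamma,i))\le\frac{(m+1)M}{Q}\le n^{-4d-4}.
\]
Let $\mathcal G$ be the event of Lemma \ref{lem:typical} intersected with
$\{\Gamma\text{ is tame}\}$. The pair $(\s,\tilde\s)$ has probability
$\pi(\s)\pi(\tilde\s)/\pi(\Gamma=\gamma)$. So \eqref{eq:cost} gives, for all
$j$ and $\eta$,
\[
\bbP(\mathcal G,\ \eta_j=\eta)\le n^C\hat\pi(\eta)\sum_i
\sum_{\substack{\gamma\text{ tame}\\ \eta\in\cA(\gamma,i)}}
\frac{\hat\pi(\cA'(\gamma,i))}{\pi(\Gamma=\gamma)}
\le n^C(m+1)MQ\,\hat\pi(\eta).
\]
Summing the increments of $F$ along the path, we find that
$\bbE[|F(\s')-F(\s)|1_{\mathcal G}]\le n^C\|\nabla F\|_{\hat\pi}$. Since
$\bbP(\mathcal G^c)\le2n^{-4d-4}$, the lemma follows.
\end{proof}

\begin{Lemma}\label{lem:pin}
If $0\le F\le1$ and $y\in W\subset[-N,N]$, then
\[
|\mu_{W\setminus y}(F)-\mu_W(F)|\le n^C\|\nabla F\|_{\mu_W}+n^{-4d-3}.
\]
\end{Lemma}

\begin{proof}
Take independent samples $\s,\s'$ of $\mu_W$ and let $\eta$ be as in
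\eqref{eq:psi}. We have $\mu_{W\setminus y}=\mu_W(\cdot\mid\s_y=1)$ and
$\mu_W(\s_y=1)\ge1/q$. So the left side is at most
$q\,\bbE|F(\s)-F(\eta)|$. On the event $\mathcal G$ of Lemma
\ref{lem:typical} with $t=r$, the component of $y$ in $D$ lies in $X$ and has
at most $6r$ sites in each fibre. Exchange it one site at a time, by
increasing $\theta$. The $j$-th pair $(\eta_j,\eta'_j)$ determines
$(\s,\s')$, so \eqref{eq:swap} gives
$\bbP(\mathcal G,\ \eta_j=\tau)\le n^C\mu_W(\tau)$. Sum the increments as
before, and use $q\varepsilon(r)\le n^{-4d-3}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}(ii)}
For a colouring $\s$ of $\La$, let $F(\s)$ be the mean of $f(s,\omega)$ over
the random open edges $\omega$ inside $\La$. Let $F_k$ be the same function
evaluated on $\La_k$. Then $F_{k+1}=F_k\circ T$.

\begin{claim}\label{claim}
We have $\|\nabla F_k\|_\nu\le n^C(\lambda+\varepsilon(R))^{1/2}$ for an
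admissible $\nu$ in each of the following cases:
\begin{enumerate}[(a)]
\item $\nu=\hat\pi$ and $k\le N/2$;
\item $\nu=\mu_W$ and $\La_k\subset W$;
\item $\nu=\mu_W$ and $W\cap\partial\La_k=\emptyset$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
Identify $\La$ with $\La_k$, and let $\nu$ also denote the law of the shadow
on the helical graph. Let $p^\nu_u$ be its conditional probabilities, with
$p^\nu_u=\xi_u$ at pinned sites. The generator
$\cL^\nu f=\sum_{u\in U}(p_u^\nu-\xi_u)\nabla_uf$ is reversible for $\nu$,
with Dirichlet form
\[
\mathcal E=\sum_{u\in U}\nu\bigl(p^\nu_u(1-p^\nu_u)(\nabla_uf)^2\bigr)
=-\nu(f\cL^\nu f)=\nu\bigl((1-f)\cL^\nu f\bigr).
\]
Recall that $0\le\nabla_uf\le1$.

In case (c) we have $p^\nu_u\le\bar p_u$. Hence
$\cL^\nu f\le\cM f\le\lambda$, and $\mathcal E\le\lambda$.

In cases (a) and (b) no site of $\La_k$ is pinned red. Blue sites and open
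edges outside $\La_k$ can only increase \eqref{eq:site} and
\eqref{eq:edge}. So $p^\nu_u\ge\bar p_u$ for all $u$, except on the event
$\mathcal B$ that some edge $e$ joins two thick clusters of
$(\omega\setminus e)|_{\La_k}$ while $p^\nu_e=p'$. On $\mathcal B$, close
such an edge. This multiplies the weight by at least $a$, and leaves a
cluster without pinned sites that contains a thick set. That cluster has a
colour $c\ge3$ with probability at least $1/2$. But on the event of Lemma
\ref{lem:typical} with $t=R$, the sites with colours $c\ge3$ lie in $X$, and
components of $X$ have at most $6R$ sites in each fibre. Thus
$\nu(\mathcal B)\le4|U|a^{-1}\varepsilon(R)$. Since
$\cL^\nu f\ge-\lambda-|U|1_{\mathcal B}$, we get
$\mathcal E\le\lambda+n^C\varepsilon(R)$.

It remains to pass from $f$ to $F_k$. Let $x\in\La_k$ be unpinned and let
$(\s,\omega)$ be sampled from $\nu$. Close the open edges at $x$ one by one,
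give $x$ the colour $c$, and then open edges at $x$ according to their
conditional law given $\s^{x,c}$. Given $\s$, the mean change of $f$ is
$F_k(\s^{x,c})-F_k(\s)$. There are at most $4d+1$ steps. Each intermediate
pair differs from $(\s,\omega)$ only at $x$ and its edges, so its law has
density at most $n^C$ with respect to $\nu$. A step that changes $f$ changes
a coordinate $u$ for which both values are possible, and then
$p^\nu_u(1-p^\nu_u)\ge n^{-C}$. By the Cauchy--Schwarz inequality,
$\nu(|F_k(\s^{x,c})-F_k(\s)|)\le n^C\mathcal E^{1/2}$. Sum over $x$ and $c$.
\end{proof}

Let $\Xi=n^C(\lambda+\varepsilon(R))^{1/2}+n^{-4d-3}$, with $C$ large enough
that, by Claim \ref{claim}, $\Xi$ bounds the right sides of Lemmas
\ref{lem:translate} and \ref{lem:pin} in the applications below. We connect
$f(\top)$ to $f(\bot)$ in four steps.

\smallskip\noindent\emph{Step 1: from $\top$ to the constant colour $2$.}
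Run the majorant chain from $\top$ for time $n$. The mean of $f$ changes by
at most $\lambda n$. With probability at least $1-|U|e^{-n}$ every edge has
rung, and then an edge can be open only if its last mark is at most $p$.
These marks are independent. Since $f$ is increasing,
\[
f(\top)\le F(\s\equiv2)+\lambda n+|U|e^{-n}.
\]

\smallskip\noindent\emph{Step 2: across the interface.}
The set $\La_{-2N}$ is pinned to colour $2$, so
$\pi(F_{-2N})=F(\s\equiv2)$. Let $k=\lfloor N/2\rfloor$. Applying Lemma
\ref{lem:translate} at most $3N$ times, with Claim \ref{claim}(a), gives
\begin{equation}\label{eq:upper}
f(\top)-\pi(F_k)\le\lambda n+|U|e^{-n}+3N\Xi .
\end{equation}

\smallskip\noindent\emph{Step 3: finding a red boundary.}
Let $K$ be the component of blue sites containing $(-\infty,-N)$, and let
$E=\{K\subset(-\infty,N/4]\}$. The reflection $x\mapsto-x$, combined with the
interchange of the colours $1$ and $2$, preserves $\pi$. Let $E'$ be the
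image of $E$ under it.

Consider the event of Lemma \ref{lem:typical} with $\s'=\s$ and $t=r$. On it,
the sites adjacent to $\gamma$ lie in an interval of length $10n^2$. The
components of $X$ have at most $54r^2$ sites, hence diameter at most
$200n^d$ in $\bbZ$. By \eqref{eq:offX}, $E$ occurs if that interval meets
$(-\infty,0]$, and $E'$ occurs otherwise. So $\pi(E)\ge1/3$.

Given $K$, the law on $W=[-N,N]\setminus(K\cup\partial K)$ is $\mu_W$. On $E$
the set $W$ contains $\La_k\cup\partial\La_k$. Since $F_k\le f(\top)$,
\begin{equation}\label{eq:lower}
f(\top)-\pi(F_k)\ge\tfrac13\Bigl(f(\top)-\max_W\mu_W(F_k)\Bigr),
\end{equation}
the maximum being over $\La_k\cup\partial\La_k\subset W\subset[-N,N]$.

\smallskip\noindent\emph{Step 4: from $\mu_W$ to $\bot$.}
Remove from such a $W$ the sites of $\partial\La_k$ one at a time, and then
those of $\La_k$. Lemma \ref{lem:pin} applies at each removal, first with
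Claim \ref{claim}(b) and then with Claim \ref{claim}(c). At the end $\La_k$
is entirely red and $F_k=f(\bot)$. Hence $\mu_W(F_k)\le f(\bot)+n^d\Xi$.

\smallskip
Combining this with \eqref{eq:upper} and \eqref{eq:lower},
\[
f(\top)-f(\bot)\le3\lambda n+3|U|e^{-n}+(9N+n^d)\Xi
\le n^{C_1}\bigl(\lambda+\varepsilon(R)\bigr)^{1/2}+n^{-2d}.
\]
All constants in this section depend only on $d$, and in particular not on
$R$. \qed

\section{Some further observations}

\subsection{The two scales}
The scales $r$ and $R$ are both logarithmic, but they cannot be merged. The
cost $n^{C_1}$ of moving the interface is exponential in $\beta r$. Thick
clusters must be absent in equilibrium for a longer time than this, which is
why $R$ is chosen after $C_1$. The resulting cost $e^{C\beta R}$ enters only
in section \ref{sec:proof}, after the coupling has been completed.

\subsection{What remains open}
The exponent in Theorem \ref{th:main} is far from the value $2$ expected for
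the mixing time, and we have not tried to optimise it or the exponent
$\alpha$. The proof also does not reach the transition temperature. It needs
the planar contours of the helical model to be small, that is, it needs a
rigid interface with a single step. In $d=3$ rigidity is expected to fail
above a roughening temperature, at least for $q=2$, and a different argument
would be required there.

\end{document}
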